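\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\oX}{\overline X}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Spectral Rigidity of Polynomial Potentials\\ on the Real Projective Plane}
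\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $V$ be a real polynomial potential on the round projective plane. We prove
that the real polynomial potentials $V'$ for which $\Delta+V'$ and $\Delta+V$
are isospectral form finitely many rotation orbits. No genericity assumption or
degree bound is needed. Following Guillemin, Mathieu approached this rigidity
problem through a conjecture in invariant theory, and an even form of Long's
Hopf polynomial shows that the conjecture fails in exactly the case required.
The moments of that polynomial vanish because a nonlinear Hamiltonian vector
field rescales it. Our main step is a converse for real polynomials on $S^2$
without axial symmetry: a deformation that preserves all moments is induced by
a vector field on the complexified sphere. An estimate in Hopf coordinates
forces this field to extend across the conic at infinity, and hence to be an
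infinitesimal rotation. It follows that the distribution of any real polynomial
on $S^2$ determines its degree, and determines its rotation orbit up to finitely
many choices. Radial transfer gives the same finiteness for ternary forms in
Gaussian variables.
\end{abstract}

\begin{center}
\small\textit{2020 Mathematics Subject Classification.}
58J53, 14D07, 44A60, 14L24
\end{center}

\section{Introduction}

Guillemin studied in \cite{Guillemin1978a,Guillemin1978b} how much of a
potential $V$ on a compact rank one symmetric space can be recovered from the
spectrum of $\Delta+V$. By his work and that of Weinstein \cite{Weinstein1977},
the spectrum determines the distribution of the averages of $V$ over closed
geodesics. This leads to rigidity theorems for special potentials
\cite{Guillemin1978b}. Zonal potentials on spheres were later treated by
Gurarie \cite{Gurarie1990}.

Mathieu returned to the problem in \cite{Mathieu1997}. That paper contains two
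conjectures. The first implies the Jacobian conjecture. The second was
motivated by Guillemin's work and was applied to isospectral rigidity on
$\RP^2$. In that case it asserts the following.
\begin{quote}
(M)\quad If $f$ is an even complex polynomial on $S^2$ and $\int_{S^2}f^m=0$
for every $m\geq1$, then $0$ lies in the closure of the orbit
$SO(3,\C)\cdot f$.
\end{quote}
By a theorem of Hilbert, (M) would make the invariants of even polynomials of
bounded degree integral over the algebra generated by the moments. An
isospectral set of potentials of bounded degree would then be a finite union of
rotation orbits.

Long disproved the first conjecture for $SU(2)$ \cite{Long2026a} and then for
every nonabelian compact connected Lie group \cite{Long2026b}. His Hopf
polynomial has an even variant which disproves (M); see
Proposition~\ref{prop:hopf}. This closes Mathieu's route but leaves the
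rigidity problem undecided, and we know of no unconditional solution. Here we
solve it affirmatively and remove the degree bound.

A \emph{polynomial} on $S^2$ is the restriction of a polynomial on $\R^3$, or
equivalently a finite sum of spherical harmonics. Its degree is the least
degree of a representative. A \emph{polynomial potential} on $\RP^2$ is an even
real polynomial on $S^2$. We write $\Delta$ for the nonnegative Laplacian of
the round metric, and count eigenvalues with multiplicity.

\begin{theorem}[Rigidity theorem]\label{thm:spectral}
Let $V$ be a polynomial potential of degree $d$ on $\RP^2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every polynomial potential isospectral to $V$ has degree $d$.
\item These potentials form at most $N(d)$ orbits of $SO(3)$, where
$N(d)<\infty$ depends only on $d$.
\item Every continuous isospectral path of polynomial potentials through $V$
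consists of rotations of $V$.
\end{enumerate}
\end{theorem}

Continuity refers to the uniform norm. The theorem comes from a statement in
which parity plays no role. Let $\sigma$ be normalized area on $S^2$, and call
real functions $f,f'$ \emph{equimeasurable} if $f_*\sigma=f'_*\sigma$. For
bounded functions this means that all their moments agree.

\begin{theorem}[Equimeasurable polynomials]\label{thm:main}
Let $f$ be a real polynomial of degree $d$ on $S^2$. The real polynomials
equimeasurable with $f$ all have degree $d$, and they form at most $N(d)$
orbits of $SO(3)$.
\end{theorem}

The substitution behind Long's coefficient identity
amounts to a Poisson relation $\{g,p\}=-p$, so the moment-preserving
deformation $\lambda\mapsto\lambda p$ is induced by a vector field on the
complexified sphere. We show that deformations of real polynomials arise in the
same way, and that reality controls the field at infinity.

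The argument is in four parts. We first use phase weights in Hopf coordinates
to prove a sharp integrability estimate for the complexified area form. The
estimate places that form in a single irreducible summand of the cohomology of
the complex level curves, so the real level curves detect all its periods.
Next, constancy of these periods in a family produces the vector field. Last,
we recover the degree from the growth of the periods and treat axially
symmetric polynomials separately. Section~\ref{sec:radial} applies Long's
radial transfer to the result.

Several ingredients have precedents. Analytic continuation of periods is the
method of Duistermaat and van der Kallen \cite{DvdK1998} for tori.
Proposition~\ref{prop:summand} adapts the familiar proof that the
transcendental part of a surface with $p_g=1$ is irreducible; see
\cite{Zarhin1983} for K3 surfaces. For generic plane Hamiltonians, the passage
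from vanishing periods to exactness goes back to Ilyashenko
\cite{Ilyashenko1969}. We use basic semialgebraic geometry \cite{BCR1998} and
invariant theory \cite{MFK1994} freely. The main cited results are collected in
the next section.

\section{Band asymptotics, moments, and Hodge theory}

For $V\in C^\infty(S^2)$, let $\widehat V(n)$ be the mean of $V$ over the great
circle orthogonal to $n\in S^2$. This is the Funk transform. It commutes with
rotations and acts on harmonics of degree $k$ by the Legendre value $P_k(0)$,
which is nonzero exactly when $k$ is even.

\begin{theorem}[Band asymptotics \cite{Weinstein1977,Guillemin1978a}]
\label{thm:band}
Let $V\in C^\infty(S^2)$ be real. For large $\ell$, exactly $2\ell+1$
eigenvalues of $\Delta+V$ lie within $\|V\|_\infty$ of $\ell(\ell+1)$. Write
them as $\ell(\ell+1)+\mu_{\ell,j}$. For every continuous function $\psi$,
\[
 \lim_{\ell\to\infty}\frac1{2\ell+1}\sum_j\psi(\mu_{\ell,j})
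 =\int_{S^2}\psi(\widehat V)\dd\sigma .
\]
\end{theorem}

\begin{theorem}[One-variable moments \cite{FPYZ2011,MugerTuset2020}]
\label{thm:onevar}
If $\varphi\in\C[x]$ and $\int_{-1}^1\varphi^m\dd x=0$ for every $m\geq1$,
then $\varphi=0$.
\end{theorem}

Let $\pi$ be a smooth projective morphism onto a smooth connected
quasi-projective variety $U$. Its fibers, of dimension $n$, may be
disconnected. Then $\VV=R^1\pi_*\C$ is a variation of Hodge structure,
polarized by a relatively ample class $\kappa$. The Hodge norm of a holomorphic
one-form $\theta$ on a fiber is given by
$\|\theta\|^2=\int i\theta\wedge\overline\theta\wedge\kappa^{n-1}$.

\begin{theorem}[Deligne, Schmid]\label{thm:hodge}
In this setting the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\VV$ is an orthogonal direct sum of complex subvariations which are
irreducible as local systems \cite[1.12--1.13]{Deligne1987}.
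\item Every global flat section of $\VV$ is induced by a class in $H^1$ of any
smooth projective compactification of the total space
\cite[4.1.1]{Deligne1971}.
\item If $U$ is the complement of a finite set in $\C$, then flat sections of
$\VV$ and $\VV^*$ on a sector at infinity have Hodge norm $O((\log|t|)^M)$ for
some $M$ \cite[Theorem~6.6]{Schmid1973}.
\end{enumerate}
\end{theorem}

Orthogonality in (i) is arranged by splitting off one irreducible subvariation
at a time. The resulting projectors are flat, preserve Hodge types, and have
norm at most one.

\begin{lemma}[Bounded lifting]\label{lem:lifting}
A morphism $r$ of polarized variations of weight one over a connected base has
a right inverse on its image which is flat, preserves Hodge types, and is
uniformly bounded.
\end{lemma}

\begin{proof}
Since $r$ preserves Hodge types, its adjoint for the Hodge metrics equals its
adjoint for the flat Hermitian polarizations. Hence $r^*$ is flat and preserves
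types, and $rr^*$ has constant eigenvalues. On the image of $r$, take
$r^*(rr^*)^{-1}$.
\end{proof}

\section{The Hopf obstruction}

Put $u=x_1+ix_2$, $v=x_1-ix_2$, and $\tau=x_3$. In these Hopf coordinates the
complexified sphere and its area form are
\[
 X=\{uv+\tau^2=1\}\subset\C^3,
 \qquad
 \omega=\frac1{4\pi i}\frac{\mathrm du}{u}\wedge\mathrm d\tau .
\]
The form $\omega$ extends to a nowhere vanishing, rotation-invariant
holomorphic form on $X$, and it restricts to $\sigma$ on $S^2$. In the
coordinates $(\tau,u)$, set $\{g,h\}=u(g_\tau h_u-g_uh_\tau)$. Then
$\{g,h\}\omega$ is a constant multiple of $\mathrm dg\wedge\mathrm dh$, so
\begin{equation}\label{eq:stokes}
 \int_{S^2}\{g,h\}\dd\sigma=0
\end{equation}
for all polynomials $g,h$.

The polynomial of \cite{Long2026b} is $p=(1+u^{-1})(1-g^2)$ with
$g=(1+u)\tau$. It satisfies $\{g,p\}=-p$, but it is not even. We use instead
\begin{equation}\label{eq:even-hopf}
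 P=(1+u^2)\bigl(v-(2u+u^3)\tau^2\bigr)^2 .
\end{equation}
To our knowledge this variant first appeared in online notes of R.~van Rijn on
the generalized vanishing conjecture. We claim no novelty for it.

\begin{proposition}[Even Hopf pair]\label{prop:hopf}
For every $m\geq1$,
\[
 \int_{S^2}P^m\dd\sigma=0,
 \qquad
 \int_{S^2}u^2P^m\dd\sigma=\int_0^1(1-x^2)^{2m}\dd x>0.
\]
Consequently \textup{(M)} is false. The polynomials $\lambda P$,
$\lambda\in\C$, have equal moments and meet infinitely many
$SO(3,\C)$-orbits.
\end{proposition}

\begin{proof}
With $g=(1+u^2)\tau$ we have $P=(1+u^{-2})(1-g^2)^2$ and $\{g,u\}=u(1+u^2)$.
Hence $\{g,P^m\}=-2mP^m$, and \eqref{eq:stokes} gives the first identity.

For the second we follow Long's calculation. Put $y=u^2$ and
$J(w)=\int_0^w(1-x^2)^{2m}\dd x$. Averaging over the phase of $u$ gives
\begin{align*}
 \int_{S^2}u^2P^m\dd\sigma
 &=[y^{m-1}]\,(1+y)^m\int_0^1\bigl(1-(1+y)^2\tau^2\bigr)^{2m}\dd\tau\\
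 &=[y^{m-1}]\,(1+y)^{m-1}J(1+y).
\end{align*}
This equals $J(1)$, because $J(1+y)\equiv J(1)$ modulo $y^{2m+1}$.

If $0$ were in the orbit closure of $P$, the Hilbert--Mumford criterion would
give a one-parameter subgroup for which $P$ has only positive weights. So would
$u^2P^m$ for large $m$, and its integral would vanish. Thus some homogeneous
invariant of positive degree is nonzero at $P$. It takes infinitely many values
on $\C P$.
\end{proof}

Theorem~\ref{thm:main} therefore has no analogue for complex polynomials with
equal moments, and its proof must use reality.

\section{Phase weights and integrability at infinity}

Let $\oX=\{uv+\tau^2=x_0^2\}\subset\PP^3$, and let $D=\{x_0=0\}$ be the conic
at infinity. The real group $SO(3)$ acts transitively on $D$. Near the point
$[x_0:u:v:\tau]=[0:1:0:0]$ there are coordinates $(z,\rho)$ in which
$D=\{\rho=0\}$ and, on $X$,
\begin{equation}\label{eq:chart}
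 u=\frac1\rho,\qquad \tau=\frac z\rho,\qquad v=\frac{\rho^2-z^2}{\rho},
 \qquad
 \omega=\frac{\mathrm dz\wedge\mathrm d\rho}{4\pi i\,\rho^2}.
\end{equation}
After a real rotation we may use this chart at any point of $D$.

Let $\cP_d$ be the space of complex polynomials on $X$ of degree at most $d$.
The degree of a nonconstant polynomial is its pole order along $D$. Thus
$f\in\cP_d$ is a section of $\mathcal O(dD)$, represented in the chart by the
polynomial $F=\rho^df$.

\begin{definition}
Let $d\geq1$. An element $f\in\cP_d$ is \emph{admissible} if
\[
 \ord_q(F|_D)\leq d
 \qquad\text{and}\qquad
 \ord_qF<d
 \qquad\text{for every }q\in D.
\]
A real polynomial is \emph{zonal} if it is a rotation of a polynomial in
$\tau$.
\end{definition}

An admissible polynomial has degree exactly $d$. The section $F|_D$ has $2d$
zeros counted with multiplicity, so admissibility also forces $d\geq2$. The
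pairs $(f,q)$ violating one of the two inequalities form a closed subset of
$\cP_d\times D$. Since $D$ is projective, the admissible polynomials form a
Zariski open subset of $\cP_d$.

\begin{lemma}[Phase weights]\label{lem:real}
Every nonzonal real polynomial $f$ of degree $d$ is admissible.
\end{lemma}

\begin{proof}
Complex conjugation acts on $D$ without fixed points and preserves the zero
divisor of $F|_D$. That divisor has degree $2d$, so each multiplicity is at
most $d$.

Rotate $q$ to the origin of the chart. Write $f=\sum_kf_k$, where $f_k$ has
weight $k$ for the phase action
$(u,v,\tau)\mapsto(\lambda u,\lambda^{-1}v,\tau)$. By \eqref{eq:chart},
$\rho^df_k$ is the homogeneous part of $F$ of degree $d-k$. If $\ord_qF\geq d$,
then $f_k=0$ for all $k>0$. Reality gives $f_{-k}=\overline{f_k}$ on $S^2$.
Hence $f=f_0$, which is a polynomial in $\tau$.
\end{proof}

\begin{proposition}[Integrability]\label{prop:integrable}
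If $f\in\cP_d$ is admissible, then
\[
 \int_X(1+|f|)^{-2s}\,\omega\wedge\overline\omega<\infty
 \qquad\text{for every }s>1/d.
\]
\end{proposition}

\begin{proof}
We may assume $1/d<s<1/(d-1)$. By \eqref{eq:chart}, it suffices to show that
$|F|^{-2s}|\rho|^{2ds-4}$ is integrable near each point of $D$. By Weierstrass
preparation we may replace $F$ by a monic polynomial
$W=\prod_{j=1}^k(z-z_j(\rho))$ with $k\leq d$.

If $k\leq d-1$, then $ks<1$. H\"older's inequality bounds the integral of
$|W|^{-2s}$ over a fixed $z$-disc uniformly in $\rho$. The remaining integral
converges because $2ds-4>-2$.

Suppose that $k=d$. Translating $z$ by the mean of the roots preserves
$\mathrm dz\wedge\mathrm d\rho$ and the order of $W$ at the origin. We may
therefore write
\[
 W=z^d+\sum_{j=2}^da_j(\rho)z^{d-j}.
\]
Since $\ord W<d$, some $a_j$ has order less than $j$. Thus
$r=\max_j|z_j(\rho)|$ satisfies $r\geq c|\rho|^\alpha$ for small $\rho$, with
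$c>0$ and $\alpha<1$. We claim that
\begin{equation}\label{eq:cluster}
 \int_\C|W|^{-2s}\dd A(z)\leq Cr^{2-2ds},
\end{equation}
where $\mathrm dA$ is planar area.

By scaling, take $r=1$. The roots have mean zero, so two of them are at
distance at least $1$. At every $z$, one factor of $W$ therefore has modulus at
least $1/2$, and
\[
 |W|^{-2s}\leq2^{2s}\sum_i\prod_{j\neq i}|z-z_j|^{-2s}.
\]
H\"older's inequality bounds the integral over $|z|\leq2$, since $(d-1)s<1$.
Outside that disc, $|W|\geq(|z|/2)^d$ and $ds>1$. This proves
\eqref{eq:cluster}.

It remains to integrate $|\rho|$ to the power
\[
 2ds-4+\alpha(2-2ds)=-2+2(ds-1)(1-\alpha),
\]
and this exponent exceeds $-2$.
\end{proof}

\begin{lemma}[Liouville property]\label{lem:liouville}
Let $f$ have degree $d\geq1$, let $\Sigma\subset\C$ be finite, and let $h$ be
holomorphic on $X\setminus f^{-1}(\Sigma)$. Suppose that
\[
 \int_X|h|^2(1+|f|)^{-2s}\,\omega\wedge\overline\omega<\infty
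\]
for some $s$ with $0\leq s\leq2/d$. Then $h$ is constant. If $s\leq1/d$, then
$h=0$.
\end{lemma}

\begin{proof}
Locally square-integrable holomorphic functions extend across hypersurfaces, so
$h$ extends to $X$. Near $D$ we have $1+|f|\leq C|\rho|^{-d}$. Hence
$|h|^2|\rho|^{2ds-4}$ is locally integrable. As $2ds-4\leq0$, the function $h$
extends to the compact surface $\oX$ and is constant. For $s\leq1/d$ the weight
$|\rho|^{2ds-4}$ is not integrable, so the constant is zero.
\end{proof}

\section{The variation containing the area form}\label{sec:variation}

Let $B$ be a point or a smooth irreducible affine curve, with smooth completion
$\overline B$. Let $b\mapsto f_b$ be a morphism from $B$ to the admissible
polynomials in $\cP_d$, and write $f(x,b)=f_b(x)$.

Resolve the indeterminacy of $f$ on $\oX\times\overline B$, making no change
where $f$ is already a morphism to $\PP^1$. We obtain a smooth projective
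variety $Z\supset X\times B$ and a morphism
\[
 \pi=(f,b):Z\longrightarrow\PP^1\times\overline B .
\]
Choose a dense Zariski open set $U\subset\C\times B$ over which $\pi$ is smooth
and the affine curve $f_b^{-1}(t)\subset X$ is dense in the fiber $C_{t,b}$.
The projective curves $C_{t,b}$ may be disconnected. Put $\VV=R^1\pi_*\C$ on
$U$.

Define a one-form $\eta_{t,b}$ on $f_b^{-1}(t)$ by
$\mathrm df_b\wedge\eta_{t,b}=\omega$. It has no zeros there. Fubini's theorem
and Proposition~\ref{prop:integrable} give
\begin{equation}\label{eq:fubini}
 2\int_\C(1+|t|)^{-2s}\|\eta_{t,b}\|^2\dd A(t)
 =\int_X(1+|f_b|)^{-2s}\,\omega\wedge\overline\omega<\infty
 \qquad(s>1/d).
\end{equation}
So $\eta_{t,b}$ is square-integrable, and hence holomorphic on $C_{t,b}$, for
almost every $(t,b)$. No polar component of the rational relative form $\eta$
can therefore dominate $U$. After shrinking $U$, we may regard $\eta$ as a
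holomorphic section of the Hodge bundle
$\VV^{1,0}\subset\VV\otimes\mathcal O_U$. After deleting finitely many points
of the curve $B$, we may also assume that every slice
$U_b=\{t:(t,b)\in U\}$ is nonempty.

\begin{proposition}[A single summand]\label{prop:summand}
The section $\eta$ takes values in a summand $\WW$ of $\VV$ which is
irreducible as a local system.
\end{proposition}

\begin{proof}
Let $e$ be the projector onto a summand in Theorem~\ref{thm:hodge}(i). Then
$e\eta$ is a holomorphic family of holomorphic one-forms, and
$\|e\eta\|\leq\|\eta\|$.

Fix $b$. The quotient $h=e\eta/\eta$ is a holomorphic function on
$f_b^{-1}(U_b)\subset X$, and
\[
 \int_X|h|^2(1+|f_b|)^{-4/d}\,\omega\wedge\overline\omega
 =2\int_\C(1+|t|)^{-4/d}\|e\eta_{t,b}\|^2\dd A(t)<\infty
\]
by \eqref{eq:fubini}. Lemma~\ref{lem:liouville} shows that $h$ is constant.
Since $e^2=e$, this constant is $0$ or $1$. By continuity it does not depend on
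$b$. The projectors sum to the identity, so one of them fixes $\eta$.
\end{proof}

Suppose now that $f_b$ is real and that $t\in U_b$ lies strictly between its
minimum and maximum on $S^2$. The level set
$\gamma_{t,b}=S^2\cap f_b^{-1}(t)$ is a nonempty union of smooth circles in
$C_{t,b}$. Orient them so that the real form $\eta_{t,b}$ is positive. The
density of $(f_b)_*\sigma$ at $t$ is then
\begin{equation}\label{eq:density}
 \delta_b(t)=\int_{\gamma_{t,b}}\eta_{t,b}>0 .
\end{equation}
Under small real changes of $t$ and $f_b$, these circles move by isotopy. Their
classes are therefore values of one local flat section $\gamma$ of $\VV^*$.

\begin{corollary}[The real cycle detects all periods]\label{cor:span}
The analytic continuations of $\gamma$ along paths in $U$, restricted to $\WW$,
span $\WW^*$.
\end{corollary}

\begin{proof}
They span a local subsystem of the irreducible system $\WW^*$. It is nonzero by
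\eqref{eq:density}.
\end{proof}

\section{Equimeasurable deformations}

\begin{theorem}[Deformations are rotations]\label{thm:deformation}
Let $\varepsilon\mapsto f_\varepsilon$ be a real-analytic semialgebraic arc of
equimeasurable nonzonal real polynomials of degree $d$. Then
\[
 \dot f_\varepsilon\in\so(3,\R)\cdot f_\varepsilon
\]
for all $\varepsilon$ outside a discrete set.
\end{theorem}

\begin{proof}
We may assume that the arc is nonconstant. Its Zariski closure in $\cP_d$ is an
irreducible complex curve. By Lemma~\ref{lem:real} and the openness of
admissibility, deleting finitely many points gives a curve $B$ as in
Section~\ref{sec:variation}. Fix $\varepsilon_0$ such that
$b_0=f_{\varepsilon_0}$ belongs to $B$ and $\dot f_{\varepsilon_0}\neq0$. Then
$\varepsilon$ extends to a holomorphic coordinate on $B$ near $b_0$.

\smallskip
\emph{Step 1: the periods are constant along $B$.}
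Choose $t_0\in U_{b_0}$ strictly between the extreme values of $f_{b_0}$ on
$S^2$. The period $\ip\gamma\eta$ is holomorphic near $(t_0,b_0)$. For real
$(t,\varepsilon)$ it is the common density \eqref{eq:density}. It is therefore
independent of $\varepsilon$ on a complex neighborhood.

Let $\xi$ be a nonzero regular vector field on $B$, regarded as a field on $U$,
and let $\nabla$ be the Gauss--Manin connection. By
Proposition~\ref{prop:summand}, $\nabla_\xi\eta$ takes values in $\WW$. It is
annihilated by $\gamma$, and hence by all analytic continuations of $\gamma$.
Corollary~\ref{cor:span} gives $\nabla_\xi\eta=0$. Thus, for each fixed $t$,
the class of $\eta_{t,b}$ is flat on the connected curve
$U^t=\{b:(t,b)\in U\}$.

\smallskip
\emph{Step 2: lifting to the level surfaces.}
Choose a dense Zariski open set $T\subset U_{b_0}$ over which $f:Z\to\PP^1$ is
smooth, and such that $\pi^{-1}(U)$ meets each surface $Z_t=f^{-1}(t)$,
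$t\in T$, in a dense subset. Fix a K\"ahler form $\kappa$ in an ample class on
the threefold $Z$. It polarizes $\HH=R^1f_*\C$ over $T$. Restriction from $Z_t$
to $C_{t,b_0}$ is a morphism of variations
\[
 r:\HH\longrightarrow\VV|_{T\times\{b_0\}}.
\]
By Step~1 and Theorem~\ref{thm:hodge}(ii), applied to the family of curves over
$U^t$, the class of $\eta_{t,b_0}$ lies in the image of $r$.
Lemma~\ref{lem:lifting} supplies holomorphic one-forms $\theta_t$ on $Z_t$,
depending holomorphically on $t\in T$, with
\begin{equation}\label{eq:lift}
 r(\theta_t)=\eta_{t,b_0},
 \qquad
 \|\theta_t\|\leq C\|\eta_{t,b_0}\| .
\end{equation}
The classes of $\theta_t|_{C_{t,b}}$ and $\eta_{t,b}$ are both flat in $b$, and
they agree at $b_0$. Holomorphic forms on a projective curve are determined by
their classes. Hence
\begin{equation}\label{eq:restrict}
 \theta_t|_{C_{t,b}}=\eta_{t,b}
 \qquad(b\in U^t).
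\end{equation}

\smallskip
\emph{Step 3: a two-form with at most a double pole.}
The relative form $\theta$ is defined modulo $\mathrm df$. Therefore
$\Omega=\mathrm df\wedge\theta$ is a well-defined holomorphic two-form on
$f^{-1}(T)\subset Z$. By \eqref{eq:lift} and \eqref{eq:fubini},
\[
 \int_Z(1+|f|)^{-4/d}\,\Omega\wedge\overline\Omega\wedge\kappa
 =2\int_\C(1+|t|)^{-4/d}\|\theta_t\|^2\dd A(t)<\infty .
\]
On a K\"ahler threefold, $\Omega\wedge\overline\Omega\wedge\kappa$ is a
positive constant times $|\Omega|^2\kappa^3$. So the coefficients of $\Omega$
are locally square-integrable on $X\times B$, and $\Omega$ extends
holomorphically there.

Near a point of $D\times B$ where $F\neq0$, the variety $Z$ coincides with
$\oX\times B$, and $|f|$ is comparable to $|\rho|^{-d}$. The same estimate
shows that $\rho^2\Omega$ is square-integrable, hence holomorphic. The
remaining points, where $\rho=F=0$, have codimension two. By Hartogs' theorem,
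$\Omega$ is a meromorphic form on $\oX\times B$ whose only pole is along
$D\times B$ and has order at most two.

\smallskip
\emph{Step 4: the vector field.}
By \eqref{eq:restrict}, $\Omega$ restricts to $\omega$ on each slice
$X\times\{b\}$. Along $\oX\times\{b_0\}$ we can thus write
\[
 \Omega=\omega+\mathrm d\varepsilon\wedge\beta,
\]
where $\beta$ is a one-form on $\oX$ with at most a double pole along $D$. The
form $\omega$ has exactly a double pole along $D$ and no zeros. Consequently
$\beta=\iota_Y\omega$ for a vector field $Y$ which is holomorphic on all of
$\oX$.

The identity $\mathrm df\wedge\Omega=0$ reads
$\dot f_{\varepsilon_0}\,\omega=\mathrm df_{\varepsilon_0}\wedge\beta$, that
is,
\begin{equation}\label{eq:field}
 \dot f_{\varepsilon_0}=Yf_{\varepsilon_0}.
\end{equation}
In the chart \eqref{eq:chart}, the right side is
$-d\,\rho^{-d-1}F\,Y(\rho)+\rho^{-d}\,Y(F)$. The left side has a pole of order
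at most $d$, and $F|_D\neq0$. Hence $Y(\rho)$ vanishes on $D$, so $Y$ is
tangent to $D$.

The holomorphic vector fields on the quadric $\oX$ form $\so(4,\C)$. Those
tangent to $D$ preserve the plane $x_0=0$ and form $\so(3,\C)$. Since
$f_{\varepsilon_0}$ and $\dot f_{\varepsilon_0}$ are real, taking real parts in
\eqref{eq:field} finishes the proof.
\end{proof}

\section{The degree, the zonal case, and completion of the proofs}

\begin{proposition}[The distribution determines the degree]\label{prop:degree}
Equimeasurable real polynomials on $S^2$ have the same degree.
\end{proposition}

\begin{proof}
Constants are recognized by their distributions, so let $f$ have degree
$d\geq1$. We show that there is a finite set $\Sigma\subset\C$ with the
following properties. At every $t_0\notin\Sigma$ in the interior of $f(S^2)$,
the density $\delta$ of $f_*\sigma$ is analytic, and its germ continues along
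all paths in $\C\setminus\Sigma$. Moreover, on the slit region
$E=\{|t|>R\}\setminus(-\infty,0)$ with $R$ large,
\begin{equation}\label{eq:threshold}
 \frac1d=\inf\Bigl\{s>0:\int_E|t|^{-2s}|\widetilde\delta(t)|^2\dd A(t)<\infty
 \text{ for every branch }\widetilde\delta\Bigr\}.
\end{equation}
Enlarging $\Sigma$ or $R$ does not change the right side. The proposition
follows by choosing the same $\Sigma$, $R$, and $t_0$ for two equimeasurable
polynomials.

Suppose first that $f$ is nonzonal, and apply Section~\ref{sec:variation} with
$B$ a point. Write $\eta=\sum_ja_j(t)w_j$ in a flat basis of $\WW$ on $E$. By
\eqref{eq:density} and Corollary~\ref{cor:span}, the branches of $\delta$ and
the functions $a_j$ have the same linear span. By
Theorem~\ref{thm:hodge}(iii), each of $\sum_j|a_j|^2$ and $\|\eta\|^2$ is
bounded by the other times a power of $\log|t|$.

The integral of $|t|^{-2s}\|\eta\|^2$ over $E$ converges for $s>1/d$ by
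\eqref{eq:fubini}. For $s\leq1/d$, the integral in \eqref{eq:fubini} diverges
by Lemma~\ref{lem:liouville} with $h=1$, while its part over $|t|\leq R$ is
finite. This proves \eqref{eq:threshold}.

Suppose next that $f=\varphi(\tau)$. Let $\Sigma$ consist of $\varphi(\pm1)$
and the complex critical values of $\varphi$. Let
$\zeta(t)=(\zeta_1(t),\ldots,\zeta_d(t))$ be the vector of local inverses of
$\varphi$. Since $\tau$ is uniform on $[-1,1]$, near $t_0$ we have
\[
 \delta(t)=c\cdot\zeta'(t)>0
 \qquad\text{for some }c\in\{0,\pm\tfrac12\}^d.
\]
Let $e$ be the orthogonal projection of $\R^d$ onto the span of the monodromy
orbit of $c$, extended complex linearly. It commutes with the monodromy
permutations. The rule $h(\zeta_j(t))=(e\zeta(t))_j$ therefore defines a
single-valued holomorphic function off a finite set.

All the $\zeta_j(t)$ are bounded for bounded $t$, and their moduli are
comparable to $|t|^{1/d}$ for large $t$. So $h$ extends to an entire function
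of at most linear growth. Differentiation gives $e\zeta'=\lambda\zeta'$ for a
constant $\lambda$, and pairing with $c=ec$ gives $\lambda=1$. Hence every
$\zeta_j'$ is a linear combination of branches of $\delta$, and conversely.
Since $|\zeta_j'|$ is comparable to $|t|^{1/d-1}$, we again obtain
\eqref{eq:threshold}.
\end{proof}

\begin{lemma}[Zonal polynomials]\label{lem:zonal}
Only finitely many $\varphi\in\C[x]$ of degree at most $d$ have a prescribed
sequence of moments $\int_{-1}^1\varphi^m\dd x$.
\end{lemma}

\begin{proof}
They form a complex algebraic set. If it were unbounded, a sequence
$\varphi_j/\|\varphi_j\|$ with $\|\varphi_j\|\to\infty$ would converge to a
nonzero polynomial whose moments of positive order all vanish. This contradicts
Theorem~\ref{thm:onevar}. A bounded complex algebraic set is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $d=0$ is trivial. By Proposition~\ref{prop:degree}, every real
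polynomial equimeasurable with $f$ has degree $d$. The zonal ones form finitely
many orbits by Lemma~\ref{lem:zonal}.

Let $\mathcal E$ be the set of nonzonal ones. By Hilbert's basis theorem,
equimeasurability in degree at most $d$ is defined by finitely many moment
equations. The zonal locus is semialgebraic, so $\mathcal E$ is semialgebraic.
Finitely many real polynomial invariants $I_1,\ldots,I_k$ separate the orbits
of the compact group $SO(3)$ on the real polynomials in $\cP_d$.

If $\mathcal E$ contained infinitely many orbits, some $I_j(\mathcal E)$ would
be an infinite semialgebraic subset of $\R$, and would contain an interval.
Semialgebraic choice would give an arc $f_\varepsilon\in\mathcal E$ with
$I_j(f_\varepsilon)=\varepsilon$, real-analytic on a subinterval. By
Theorem~\ref{thm:deformation}, the derivative of $I_j(f_\varepsilon)$ would
vanish at some point. This is a contradiction.

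Finally, the pairs of invariant vectors of equimeasurable polynomials of degree
$d$ form a semialgebraic subset of $\R^k\times\R^k$. Its fibers over the first
factor are finite, so their cardinalities have a uniform bound $N(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Regard $V$ as an even function on $S^2$. The spectrum on $\RP^2$ is the
spectrum on even functions. Applying the min--max principle separately to even
and odd functions shows that, apart from finitely many eigenvalues, it consists
of the clusters of Theorem~\ref{thm:band} with $\ell$ even. Isospectral
potentials therefore have equimeasurable Funk transforms.

On even polynomials, the Funk transform is a rotation-equivariant bijection
that preserves degree. Assertions (i) and (ii) follow from
Theorem~\ref{thm:main}. Distinct orbits are disjoint compact sets, so a
continuous path in a finite union of orbits stays in one of them. This proves
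(iii).
\end{proof}

On the sphere itself, no parity assumption on the deformation is needed.

\begin{corollary}[Even potentials on $S^2$]\label{cor:sphere}
Let $V_\varepsilon$, $0\leq\varepsilon\leq1$, be a continuous path of real
polynomials on $S^2$ such that the operators $\Delta+V_\varepsilon$ are
isospectral. Then the even part of $V_\varepsilon$ is a rotation of the even
part of $V_0$. If $V_0$ is even, then $V_\varepsilon$ is a rotation of $V_0$.
\end{corollary}

\begin{proof}
The Funk transform annihilates odd functions, so the preceding proof applies to
the even parts. The first heat coefficients show that $\int V\dd\sigma$ and
$\int V^2\dd\sigma$ are spectral invariants on the round sphere
\cite{Gilkey1995}. The $L^2$-norm of the odd part is therefore constant along
the path.
\end{proof}

\section{Transfer to radial measures}\label{sec:radial}

The question of recovering a form from its distribution in Gaussian variables
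goes back to Gr\"unbaum \cite{Grunbaum1975}. The orbit averaging of
\cite[Section~4]{Long2026b} gives finiteness for ternary forms of every degree.
Call a polynomial on $\C^2$ \emph{phase-balanced} if it is invariant under
multiplication by unit scalars.

\begin{corollary}[Radial finiteness]\label{cor:radial}
Let $\mu$ be a probability measure with finite moments of all orders which is
not concentrated at the origin.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\mu$ is an $SO(3)$-invariant measure on $\R^3$, then the real forms
of degree $d$ with a given distribution under $\mu$ comprise finitely many
$SO(3)$-orbits.
\item If $\mu$ is an $SU(2)$-invariant measure on $\C^2$, then the real
phase-balanced forms of degree $2d$ with a given distribution under $\mu$
comprise finitely many $SU(2)$-orbits.
\end{enumerate}
\end{corollary}

\begin{proof}
For a form $H$ as in (i), averaging over orbits gives
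\[
 \int_{\R^3}H^m\dd\mu
 =\Bigl(\int_{\R^3}|x|^{dm}\dd\mu\Bigr)\int_{S^2}H^m\dd\sigma .
\]
The first factor is positive, so the distribution of $H$ determines that of
$H|_{S^2}$. Restriction to $S^2$ is injective on forms of degree $d$, and
Theorem~\ref{thm:main} applies.

In (ii), the same calculation reduces to $S^3$. The Hopf map $S^3\to S^2$ is
equivariant and preserves normalized measure. It identifies phase-balanced
forms of degree $2d$ with polynomials of degree at most $d$ on $S^2$.
\end{proof}

\section{Further remarks}

\begin{remark}[Finiteness and uniqueness]
One cannot take $N(d)=1$ in Theorem~\ref{thm:main}, even for even polynomials
and even if reflections are allowed. Phase averaging shows that
$\operatorname{Re}u^4$ and $(1-\tau^2)\operatorname{Re}u^2$ are equimeasurable.
They attain their maxima at four points and two points respectively. We do not
know whether higher spectral invariants always remove such ambiguities in
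Theorem~\ref{thm:spectral}.
\end{remark}

\begin{remark}[Where reality enters]
The top homogeneous part of the polynomial \eqref{eq:even-hopf} is $u^8\tau^4$.
It has a zero of order $20$ on $D$, whereas admissibility allows order at most
$12$. The Hamiltonian field that rescales $P$ has a pole along $D$.
Lemma~\ref{lem:real} and Theorem~\ref{thm:deformation} exclude this behavior
for real polynomials.
\end{remark}

\begin{remark}[Scope]
All potentials and deformations above are polynomial. We make no claim about
deformations through arbitrary smooth potentials, about the odd part of a
general potential on $S^2$, or about rank one spaces of higher dimension.
\end{remark}

\end{document}
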